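\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\al{\alpha}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\dmax{d_{\max}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}
\title[Conjugate dimension without the classification]
{The conjugate dimension of algebraic numbers without the
classification of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berry, Dubickas, Elkies, Poonen and Smyth found the least and the
greatest degree of an algebraic number whose conjugates span a
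$\Q$-vector space of dimension $n$. Their proof quotes Feit's theorem
on the largest finite subgroups of $\GL_n(\Q)$, which rests on the
classification of finite simple groups. We give an elementary proof of
both theorems, for every $n$. It sharpens Minkowski's bound by means of
commutators in Sylow subgroups and short vectors in invariant lattices.
\end{abstract}

\maketitle

\section{Introduction}

For $\al\in\Qbar$, write $d(\al)$ for its degree and $n(\al)$ for its
\emph{conjugate dimension}, the dimension over $\Q$ of the span of its
conjugates. Put $\dmax(n)=c_n2^nn!$, with $c_n$ as in Table~\ref{Ta1}.
Our aim is a simpler proof of the main theorem of \cite{BDEPS}.

\begin{theorem}\label{T:main}
If $\al\in\Qbar$ and $n(\al)=n$, then $n\leq d(\al)\leq\dmax(n)$.
Both bounds are attained for every $n\geq1$.
\end{theorem}

\begin{table}[ht]
\begin{center}
\begin{tabular}{r|r|l|r}
$n$ & $c_n$ & A group of order $\dmax(n)$ & $\dmax(n)$\\ \hline
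2 & 3/2 & $W(G_2)$ & 12\\
4 & 3 & $W(F_4)$ & 1152\\
6 & 9/4 & $W(E_6)\times\{\pm1\}$ & 103680\\
7 & 9/2 & $W(E_7)$ & 2903040\\
8 & 135/2 & $W(E_8)$ & 696729600\\
9 & 15/2 & $W(E_8)\times W(A_1)$ & 1393459200\\
10 & 9/4 & $W(E_8)\times W(G_2)$ & 8360755200\\
otherwise & 1 & $W(B_n)$ & $2^nn!$
\end{tabular}
\vspace*{1ex}
\caption{The function $\dmax$}\label{Ta1}
\end{center}
\end{table}

Nearly all the difficulty lies in the following statement, which is
quoted without proof in \cite{BDEPS}.

\begin{theorem}[Feit]\label{T:feit}
A finite subgroup of $\GL_n(\Q)$ has order at most $\dmax(n)$.
\end{theorem}

Feit's argument \cite{Feit} was never published, and it relies on an
unpublished manuscript of Weisfeiler. Friedland \cite{Fr} treated
sufficiently large $n$, also using Weisfeiler's work. R\'emond \cite{Re}
published a proof of Feit's theorem based on the work of Collins
\cite{Co1,Co2} on Jordan's theorem. All these arguments need the
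classification of finite simple groups, and Collins also needs lower
bounds for the degrees of the representations of each quasisimple group.

The simplification here is that none of this is used. We prove
Theorem~\ref{T:feit} from the classical results listed in
Section~\ref{S:classical}, and no simple group appears. The order of a
finite $G\leq\GL_n(\Q)$ divides Minkowski's number $M(n)$, which exceeds
$2^nn!$ by a factor of only about $1.71^n$. To save this factor, we
\begin{enumerate}
\item reduce to a primitive group of maximal order without reflections;
\item show that we save about $2^n$ at the primes $2$ and $3$, unless
$G$ has a suitable element $t$ with $\dim(1-t)\Q^n\leq4$;
\item use such a $t$, and the absence of roots in invariant lattices, to
show that $G$ acts with a tiny kernel on a space of dimension at most
$n/2$ over $\F_2$ or $\F_3$, which saves even more; and
\item remove the irregular contribution of the large primes to $M(n)$.
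\end{enumerate}
The numerical work consists of two small tables, which can be checked
by hand.

Several ingredients have a history. The reduction to primitive groups
is standard. Lemma~\ref{L:comm} is in the spirit of Bochert's argument
for permutation groups \cite{Bo}, and the product $\#A\,\#B$ in it is
familiar from Chermak and Delgado \cite{CD}. Determinant and packing
bounds like Lemma~\ref{L:short} are common in work on symplectic
automorphisms; see for instance \cite[Lemma 2.3]{WZ} and \cite{FWZ}.
Lemma~\ref{L:O2} belongs to P.~Hall's theory of groups of symplectic
type, and the use of orthogonal components in Section~\ref{S:large}
goes back to Eichler and Kneser \cite{Kn}. Section~\ref{S:numbers}
follows \cite{BDEPS} in using the theorems of Chevalley and Hilbert, but
dispenses with normal bases and the regular representation.

\section{Finite subgroups of $\GL_n(\Q)$ in general}

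\subsection{Notation and classical results}\label{S:classical}
Let $V=\Q^n$. A finite group $G\leq\GL(V)$ preserves a positive definite
rational form $(x,y)$; we call $|x|^2=(x,x)$ the \emph{norm} of $x$.
The \emph{support} of $g\in G$ is $\supp g=(1-g)V$, and its dimension is
the \emph{rank} of $g$. A commutator $[g,h]$ has rank at most twice that
of $g$. We call $G$ \emph{primitive} if $V$ is not a direct sum of two
or more nonzero subspaces permuted by $G$. In that case $V$ is isotypic
under any normal subgroup $N$, by Clifford's theorem. Hence
\begin{equation}\label{E:faithful}
\text{$N$ acts faithfully on every nonzero $N$-stable subspace.}
\end{equation}

Write $k_p$ for the $p$-part of an integer $k$, and put
\[
M(n)=\prod_p\ \prod_{j\geq1}p^{\fl{n/\varphi(p^j)}},\qquad
\text{so that}\quad M(n)_p=p^m(m!)_p\quad\text{with } m=\fl{n/(p-1)}.
\]
Besides the classification of Weyl groups \cite{Hu}, the proof of
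Theorem~\ref{T:feit} uses the following facts.
\begin{enumerate}
\item[(A)] (Minkowski, Schur; \cite[Theorems 1 and 2]{Se}.) The order of a
finite subgroup of $\GL_n(\C)$ with rational traces divides $M(n)$.
\item[(B)] (\cite[Theorem $1'$]{Se}.) Let $C_p\wr S_m$ act on
$\Q(\zeta_p)^m\oplus\Q^{n-m(p-1)}$, trivially on the last summand. Every
finite $p$-subgroup of $\GL_n(\Q)$ is conjugate to a subgroup of it.
\item[(C)] (Baer; see \cite{AL} for a two-page proof.) If any two
conjugates of an element $t$ of a finite group $H$ generate a $2$-group,
then $t$ lies in the largest normal $2$-subgroup $O_2(H)$.
\item[(D)] (Hermite's constants; \cite[Chapter 1]{CS}.) A lattice $J$ of
rank $r$ has a nonzero vector of norm at most $\gamma_r(\det J)^{1/r}$,
where $\gamma_r\leq\sqrt2$ for $r\leq4$, $\gamma_r<2$ for $r\leq7$, and
$\gamma_8=2$.
\end{enumerate}
By (A), the number $\iota(G)=M(n)/\#G$ is an integer. We shall bound it
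from below.

\subsection{Imprimitive groups and reflections}

\begin{lemma}\label{L:dmax}
For positive integers $a,b,k$ we have $\dmax(a)\dmax(b)\leq\dmax(a+b)$
and $\dmax(a)^kk!\leq\dmax(ak)$.
\end{lemma}

\begin{proof}
The first inequality says that $c_ac_b\leq\binom{a+b}{a}c_{a+b}$. Note
that $1\leq c_a\leq a$ for $a\ne8$. If neither $a$ nor $b$ is $8$, use
$ab\leq\binom{a+b}a$. If $b=8$, there is equality for $a=1,2$, while
$\frac{135}2c_a\leq\binom{a+8}8$ for $a\geq3$. For the second inequality
let $k\geq2$. Table~\ref{Ta1} gives $c_a^2\leq\binom{2a-1}{a-1}$, so
$c_a^k\leq\prod_{j=2}^k\binom{ja-1}{a-1}=(ak)!/(a!^k\,k!)$, which suffices.
\end{proof}

\begin{lemma}\label{L:reflection}
If $G$ is primitive and contains a reflection, then $\#G\leq\dmax(n)$.
\end{lemma}

\begin{proof}
The reflections in $G$ generate a normal subgroup $W$. Since $V$ is
isotypic under $W$, this is an irreducible Weyl group of rank $n$. It is
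transitive on its chambers, and the stabilizer in $G$ of a chamber acts
faithfully on the Coxeter graph. The graph symmetries of $B_2,G_2,F_4$
are not induced by rational isometries, because $2$ and $3$ are not
squares. So $\#G$ is at most $2(n+1)!$ in type $A_n$ ($n\geq2$), at most
$2^nn!$ in types $A_1$, $B_n$ and $D_n$ ($n\geq5$), at most $1152$ in
type $D_4$, and at most the entry of Table~\ref{Ta1} in the exceptional
types.
\end{proof}

\subsection{Sylow subgroups for the primes $2$ and $3$}
Let $t$ be an element of order $p\in\{2,3\}$ in a finite group
$H\leq\GL(V)$. We call $t$ \emph{special in $H$} if it lies in a
$p$-subgroup $Q\leq H$ such that $\supp t$ is contained in a $Q$-stable
subspace $U$ with $U\otimes\R$ irreducible under $Q$.

\begin{lemma}\label{L:comm}
Let $(p,b)$ be $(2,2)$, $(2,4)$ or $(3,6)$. Let $H=\langle A,B\rangle$ be
a $p$-subgroup of $\GL(V)$ whose irreducible constituents in $V$ have
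dimension at most $b$.
\begin{enumerate}
\item[(i)] If $\#A\,\#B>p^{2\dim V/(p-1)}$, then $[A,B]$ contains an
element of rank at most $\min(b,4)$ that is special in $H$.
\item[(ii)] If $p=3$, $V\neq0$ and $\#H\geq3^{\dim V/2}$, then $H$
contains such an element.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use induction on $d=\dim V$. Suppose that $V=V_1\oplus V_2$, with
both summands nonzero and $H$-stable. Let $A_1$ and $A_2$ be the image
and kernel of $A\to\GL(V_1)$. Let $B_2$ and $B_1$ be the image and kernel
of $B\to\GL(V_2)$. Then $A_i$ and $B_i$ act faithfully on $V_i$, and
\begin{equation}\label{E:split}
\#A\,\#B=(\#A_1\,\#B_1)(\#A_2\,\#B_2).
\end{equation}
So one of the two pairs, say the first, satisfies the hypothesis, and we
get a special element in $[A_1,B_1]$. Since $B_1$ is trivial on $V_2$,
this element extended by the identity on $V_2$ lies in $[A,B]$. It is
special in $H$, as we see by replacing $Q$ by its preimage in $H$.

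Now let $V$ be irreducible. By (B), $d\in\{1,2,4\}$ if $p=2$, and
$d\in\{1,2,6\}$ if $p=3$. The group $H$ acts faithfully on each
constituent of $V\otimes\R$, since the complex constituents are Galois
conjugate. If $V\otimes\R$ is reducible, then $H$ therefore embeds in the
orthogonal group $O(d/2)$. The finite $p$-subgroups of these orthogonal
groups are cyclic or dihedral. Hence
\begin{equation}\label{E:real}
\text{$V\otimes\R$ is irreducible if $\#H$ exceeds $2$, $16$, $9$ for
$d=2$, $4$, $6$ respectively.}
\end{equation}

Let $p=2$. The center $Z$ of $H$ lies in a field, so it is cyclic. We
claim that $\#H\,\#Z\leq4^d$. This is clear from (B) for $d\leq2$. For
$d=4$, either $H$ is a Sylow $2$-subgroup of $W(B_4)$, with $\#H=128$ and
$\#Z=2$, or $\#H\leq64$ and $\#Z\leq4$, or $H=Z$ has order $8$. This
proves the claim. If $A$ and $B$ commuted, we would have
$\#A\,\#B=\#H\,\#(A\cap B)\leq4^d$. So the normal subgroup $[A,B]$ is
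nontrivial. It then meets $Z$ nontrivially, so contains $-1$. This
element is special by \eqref{E:real}, as $\#H>2^d$.

Let $p=3$. The hypothesis forces $d=6$, so we may assume that
$H\leq\Delta=C_3\wr C_3$, a group of order $81$. One of $A,B$ is $\Delta$
and the other has index at most $3$. Then $\Delta/[A,B]$ has a central
subgroup of index at most $3$, so is abelian. Thus $[A,B]$ contains the
derived group $\Delta'$, and with it
$\operatorname{diag}(\zeta_3,\zeta_3^{-1},1)$. This element has rank $4$,
and is special by \eqref{E:real}.

(ii) Take $A=B=H$, and split $V$ as above with $V_1$ irreducible,
allowing $V_2=0$. By (i) and \eqref{E:split}, we may assume that
$\#A_1\,\#B_1\geq3^{\dim V_1}$. Here $B_1$ is normal in $A_1$, and
$\dim V_1\neq1$. If $\dim V_1=2$, a generator of $B_1$ will do. If
$\dim V_1=6$, then $\#A_1\geq27$, and either $\#B_1\geq27$, or $\#B_1=9$
and $A_1=\Delta$. In both cases $B_1$ is normal in $\Delta$ of index at
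most $9$, so it contains $\Delta'$. We conclude as before.
\end{proof}

\begin{corollary}\label{C:sylow}
Let $n\geq2$, and let $G\leq\GL_n(\Q)$ be finite.
\begin{enumerate}
\item[(i)] If $G$ has no special involution of rank at most $2$, then
$2^{\fl{n/2}}$ divides $\iota(G)$.
\item[(ii)] If $G$ has no special involution of rank at most $4$, then
$2^{\fl{n/2}+\fl{n/4}}$ divides $\iota(G)$.
\item[(iii)] If $G$ has no special element of order $3$ and rank at most
$4$, then $3^{\fl{n/6}+1}$ divides $\iota(G)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $(p,b)=(2,2)$, $(2,4)$, $(3,6)$ respectively. By (B), a Sylow
$p$-subgroup $P$ of $G$ acts faithfully on $\Q(\zeta_p)^m$, through a
subgroup of $C_p\wr S_m$. Since $b/(p-1)$ is a power of $p$, it permutes
$\fl{n/b}$ blocks of coordinates, each of dimension $b$ over $\Q$, and
preserves the smaller block that remains. Let $H\leq P$ preserve every
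block. Lemma~\ref{L:comm}, with $A=B=H$, gives $\#H\leq p^m$, strictly if
$p=3$. Also $[P:H]$ divides $\fl{n/b}!$. Now compare with
$M(n)_p=p^m(m!)_p$.
\end{proof}

\section{Primitive groups and their lattices}

All lattices in $V$ have full rank, and $L^*$ denotes the dual of $L$.

\subsection{Two lemmas}

\begin{lemma}\label{L:O2}
If $G$ is primitive, every nontrivial element of $O_2(G)$ has rank at
least $n/2$.
\end{lemma}

\begin{proof}
Let $C$ be maximal among the abelian normal subgroups of $G$ contained in
$O_2(G)$. Since $V$ is isotypic, $C$ lies in a field, so its nontrivial
elements have rank $n$. Given $x\in O_2(G)\setminus C$, it is therefore
enough to find a nontrivial commutator $[x,z]$ in $C$.

Let $F$ be the centralizer of $C$ in $O_2(G)$. If $x\notin F$, take
$z\in C$. Otherwise let $Z/C$ be the center of $F/C$. By maximality, the
center of $Z$ is $C$. So the normal subgroup $C_F(Z)/C$ of the $2$-group
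$F/C$ meets the center trivially, and must be trivial. Thus $x$ does not
centralize $Z$, and we take $z\in Z$.
\end{proof}

\begin{lemma}\label{L:short}
Let $z$ be an isometry of prime order $q$ and rank $r$ of an integral
lattice $L$. Put $U=\supp z$ and $I=L\cap U$. Let $J$ be a group with
$I+(1-z)L^*\subseteq J\subseteq L^*\cap U$. Then $J$ has a nonzero vector
of norm at most $\gamma_r\,q^{1/(q-1)}[J:I]^{-1/r}$.
\end{lemma}

\begin{proof}
The orthogonal projection of $L^*$ on $U$ is the dual $I^*$ of $I$ in
$U$. Hence $(1-z)I^*\subseteq J\subseteq I^*$, and
$[I^*:J]\leq\det(1-z\,|\,U)=q^{r/(q-1)}$. Since $\det J=[I^*:J]/[J:I]$,
the result follows from (D).
\end{proof}

\subsection{Groups with a special element}
Put $\rho_q=M(n)_q/M(\fl{n/2})_q$.

\begin{proposition}\label{P:special}
Let $G$ be a finite subgroup of $\GL_n(\Q)$ of maximal order. Suppose
that $G$ is primitive and contains no reflection. Let $t\in G$ be
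special, of order $p$ and rank at most $4$.
\begin{enumerate}
\item[(i)] If $p=3$, then $\rho_2\rho_5\rho_7$ divides $2\iota(G)$.
\item[(ii)] If $p=2$, and either $n\notin\{8,16\}$ or $t$ has rank at
most $2$, then $\rho_3\rho_5\rho_7\rho_{11}\rho_{13}$ divides
$45\iota(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By maximality, $G$ is the full isometry group of any $G$-stable lattice.
So $-1\in G$, and an integral $G$-stable lattice has no vector of norm
$1$ or $2$, since the reflection in such a vector would preserve it.

\smallskip\noindent\emph{Step 1: choice of a lattice.}
Start with a maximal integral $G$-stable lattice $L$. Then $L^*/L$ has
squarefree exponent, for otherwise some $L+\ell(L^*\cap\ell^{-2}L)$ would
be larger and still integral. For a prime $\ell$, let
$\Lambda=L\otimes\Z_\ell$, and put
\[
X_\ell=\Lambda/\ell\Lambda^*,\qquad Y_\ell=\Lambda^*/\Lambda.
\]
These are $\F_\ell G$-modules whose dimensions add up to $n$, and almost
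all $Y_\ell$ vanish. Replacing $L$ by $L^*\cap\ell^{-1}L$ and multiplying
the form by $\ell$ keeps $L$ integral and the exponent squarefree. This
operation exchanges $X_\ell$ with $Y_\ell$, and does not affect the
modules at other primes.

Let $Q\leq G$ have order prime to $\ell$. By Maschke's theorem and the
lifting of idempotents, $\Lambda$ has a $Q$-stable direct summand
$\Lambda_0$ whose reduction maps isomorphically onto $X_\ell$. The form
on $X_\ell$ is nondegenerate, so $\Lambda_0$ is unimodular. We obtain a
$Q$-stable orthogonal decomposition
\begin{equation}\label{E:jordan}
\Lambda=\Lambda_0\perp\Lambda_1,\qquad
\Lambda_0/\ell\Lambda_0\cong X_\ell,\qquad
\Lambda_1/\ell\Lambda_1\cong Y_\ell.
\end{equation}

Now let $\ell\neq p$, and take $Q$ and $U$ from the definition of a
special element. The $Q$-translates of $\supp t$ span $U$. So a rational
self-adjoint operator commuting with $Q$ preserves $U$, and it is scalar
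there because $U\otimes\R$ is irreducible. The orthogonal projection on
$\Lambda_0$ is a $\Q_\ell$-linear combination of such operators. It is
therefore $0$ or $1$ on $U$, and so $t$ acts trivially on $X_\ell$ or on
$Y_\ell$. After finitely many exchanges we may assume that
\[
\text{$t$ acts trivially on $Y_\ell$ for all $\ell\neq p$,}\qquad
\text{and}\qquad\dim Y_p\leq n/2.
\]
Let $K$ be the kernel of the action of $G$ on $Y_p$.

\smallskip\noindent\emph{Step 2: if $p=3$, then $\#K$ divides $6$.}
Put $L^\sharp=L^*\cap\frac13L$, so that $L^\sharp/L=Y_3$ and
$(1-t)L^*\subseteq L^\sharp$. Apply Lemma~\ref{L:short} to $t$ and
$J=L^\sharp\cap\supp t$. A shortest nonzero $y\in J$ has norm at most
$\sqrt6<3$, so $y\notin L$. Hence $[J:I]\geq3$, and the lemma now gives
$|y|^2\leq\sqrt2\cdot3^{1/4}<2$. Inner products in $L^\sharp$ lie in
$\frac13\Z$. As $y+ty+t^2y=0$, we have $|y|^2=-2(y,ty)\in\frac23\Z$. So
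$|y|^2\leq4/3$.

Let $y',y''$ be distinct elements of the orbit $Ky$. Their difference
lies in $L$, and its norm $2|y|^2-2(y',y'')$ lies in
$\Z\cap\frac23\Z=2\Z$. This norm is thus at least $4$, which gives
$(y',y'')\leq|y|^2-2\leq-|y|^2/2$. Since the sum of the orbit has
nonnegative norm, the orbit has at most three elements. By
\eqref{E:faithful}, $K$ acts faithfully on it.

\smallskip\noindent\emph{Step 3: if $p=2$, then the odd part of $\#K$
divides $45$.}
Let $K'$ be the normal subgroup of $G$ generated by the elements of odd
order in $K$. Let $L_0$ be the sublattice of vectors of even norm in $L$;
its nonzero vectors have norm at least $4$. In the chain
$L_0\subseteq L\subseteq L^*\subseteq L_0^*$, the outer indices are at
most $2$, and $K$ is trivial on the $2$-part of each factor. So $K'$ is
trivial on the $2$-part of $L_0^*/L_0$. All conjugates of $t$ are trivial
on the odd part.

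For $k\in K'$, it follows that $x=t\cdot ktk^{-1}\in K'$ is trivial on
$L_0^*/L_0$. Its rank is at most $8$. If a power $z$ of $x$ has prime
order $q$ and rank $r$, then Lemma~\ref{L:short}, for $L_0$ and $J=I$,
gives $\gamma_r\,q^{1/(q-1)}\geq4$. By (D), this forces $q=2$ and $r=8$.

In particular every such $x$ has $2$-power order. By (C),
$t\in O_2(K'\langle t\rangle)$, and so $x\in O_2(K')\leq O_2(G)$. Suppose
that $x\neq1$. Then $t$ has rank $4$, and $O_2(G)$ contains an involution
$z$ of rank $8$. It also contains $-z$, of rank $n-8$.
Lemma~\ref{L:O2} gives $n\in\{8,16\}$, contrary to hypothesis. Thus $K'$
centralizes $t$. By \eqref{E:faithful} it acts faithfully on $\supp t$,
so $\#K'$ divides $M(4)=2^7\cdot45$. Finally, $K/K'$ is a $2$-group.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $q\in\{2,5,7\}$ if $p=3$, and $q\in\{3,5,7,11,13\}$ if $p=2$. Then
$p$ and $-1$ generate $(\Z/q^j\Z)^*$ for all $j$. (For odd $q$, one of
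$\pm p$ is a primitive root modulo $q^2$.) Apply \eqref{E:jordan} with
$\ell=p$ to a Sylow $q$-subgroup $Q$ of $G$. The character $\chi$ of $Q$
on $\Lambda_1$ takes values in $\Q_p$, so $\chi(g^p)=\chi(g)$. It is
self-dual, so $\chi(g^{-1})=\chi(g)$. Hence $\chi$ is rational-valued. Its
degree is at most $n/2$, and its kernel lies in $K$. By (A), $\#Q$
divides $(\#K)_q\,M(\fl{n/2})_q$. Steps 2 and 3 complete the proof.
\end{proof}

\subsection{Large primes}\label{S:large}
Let $\Pi(n)$ be the product of the primes $p\geq11$ for which
$p\fl{n/(p-1)}>n+2$.

\begin{proposition}\label{P:large}
If $G$ is primitive, then $\Pi(n)$ divides $\iota(G)$.
\end{proposition}

\begin{proof}
Let $p$ divide $\Pi(n)$, and write $n=m(p-1)+f$ with $0\leq f<p-1$, so
that $m>f+2$. Suppose that $p\nmid\iota(G)$. By (B), there are an
orthogonal decomposition $V=U_0\perp U_1\perp\dots\perp U_m$ and elements
$g_1,\dots,g_m\in G$ of order $p$, with $\supp g_i=U_i$,
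$\dim U_i=p-1$ and $\dim U_0=f$. Write $v_i$ for the component of $v$ in
$U_i$.

Let $L$ be any $G$-stable lattice. Its minimal vectors span $V$. They
cannot all lie in $U_i\cup U_i^\perp$, for $i\geq1$: otherwise the
connected components of their non-orthogonality graph would span two or
more orthogonal subspaces permuted by $G$. Let $L_i$ be the projection of
$L$ on $U_i$. Then $(1-g_i)L_i\subseteq L$ has index $p$ in $L_i$, and
projection gives a homomorphism
\[
\pi_L\colon L\longrightarrow\bigoplus_{i=1}^mL_i/(1-g_i)L_i\cong\F_p^m.
\]

\smallskip\noindent\emph{The image of $\pi_L$ has dimension at least
$m-1$.}
To prove this, scale so that the minimal norm is $1$. If $v\in L$ and
$v_i\ne0$ with $i\geq1$, then the vectors $v-g_i^kv$ $(0<k<p)$ are
nonzero, with average norm $2p|v_i|^2/(p-1)$. So
$|v_i|^2\geq(p-1)/2p>1/3$. Thus a minimal vector has at most two nonzero
components among $v_1,\dots,v_m$. Call it \emph{double} if it has two; in
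that case $|v_0|^2\leq1/p$ and $|v_i|^2\leq(p+1)/2p$.

Join $i$ and $j$ in $\{1,\dots,m\}$ when some double vector has
$v_i,v_j\neq0$. If $v$ is minimal and $0\neq v_i\neq v$, then
$v_i\notin L$, so the $i$-th coordinate of $\pi_L(v)$ is nonzero. For each
connected component $C$ of this graph, the image of $\pi_L$ therefore
contains a subspace of $\F_p^C$ of codimension at most $1$. It contains
all of $\F_p^C$ unless
\begin{equation}\label{E:C}
\text{every minimal $v$ with $v_i\neq0$ for some $i\in C$ is double or
lies in $U_i$.}
\end{equation}
So it suffices to show that \eqref{E:C} forces $C=\{1,\dots,m\}$.

Assume \eqref{E:C}. By the second paragraph of the proof, there is a
double vector $v$ with $v_i,v_j\neq0$ and $i,j\in C$. Say that minimal
vectors $w,w'$ are \emph{linked} if $|(w,w')|>p^{-1/2}$. The group $G$
permutes the connected components for this relation; let $S$ be that of
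$v$. A minimal vector with a nonzero component indexed by $C$ has
$U_0$-component of norm at most $1/p$. It is therefore not linked to a
minimal vector with no such component. Hence
$S\subseteq U_0+\sum_{k\in C}U_k$.

If $w$ is double and $w_i\neq0$, the average of $(w,g_i^kw)$ over
$0<k<p$ is
\[
1-\frac{p|w_i|^2}{p-1}\geq\frac{p-3}{2(p-1)}\geq\frac25>p^{-1/2}.
\]
So $g_i$ preserves the connected component of $w$. In particular $S$ is
stable under $g_i$ and likewise $g_j$, and its span contains $U_i+U_j$.
No translate $hS$ can then lie in $U_i$. By \eqref{E:C} and
connectedness, $hS$ either is orthogonal to $U_i$ or contains a double
vector $w$ with $w_i\neq0$. In both cases $g_i$ preserves $hS$.

Thus $S$ is stable under the normal closure $N$ of $g_i$. Now $V$ is
isotypic under $N$, and the multiplicity is $1$ because $g_i$ has rank
only $p-1$. So $S$ spans $V$, and $C=\{1,\dots,m\}$, as required.

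\smallskip
Finally we apply this to both $L$ and $L^*$. For $x\in L$ and
$x'\in L^*$, the class of $(x_i,x_i')$ modulo $\Z$ depends only on the
$i$-th coordinates of $\pi_L(x)$ and $\pi_{L^*}(x')$. It is not always
zero, since otherwise $L_i\subseteq L$ and all minimal vectors of $L$
would lie in $U_i\cup U_i^\perp$. So $\sum_{i\geq1}(x_i,x_i')$ defines a
perfect pairing between the two copies of $\F_p^m$. Under it,
$\pi_L(L\cap U_0^\perp)$ is orthogonal to $\pi_{L^*}(L^*)$. These spaces
have dimensions at least $m-1-f$ and $m-1$, because
$L/(L\cap U_0^\perp)\cong\Z^f$. Hence $m\leq f+2$, a contradiction.
\end{proof}

\section{The maximal order}

\subsection{The size of Minkowski's number}
Put $R(n)=M(n)/(2^nn!)$. Then $R(n)=\prod_{p>2}p^{e_p}$, where
\[
e_p=\sum_{j\geq1}\bigl(a_j-\fl{n/p^j}\bigr),\qquad
a_j=\fl{n/\varphi(p^j)}.
\]
For odd $n$ we have $R(n)=R(n-1)/n$. Table~\ref{Ta2} lists $R(n)$ and
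$\beta=\lceil\log_2R(n)\rceil$ for even $n$ from $10$ to $62$. In this
range $R(n)<2^n$, except for
\[
R(12)=12285,\qquad R(20)=1403325,\qquad R(24)=24877125,
\]
each of which is less than $3\cdot2^n$.

\begin{table}[ht]
\begin{center}\footnotesize
\renewcommand{\arraystretch}{1.2}
\def\.{{\cdot}}
\begin{tabular}{r|l|r||r|l|r||r|l|r}
$n$&$R(n)$&$\beta$&$n$&$R(n)$&$\beta$&$n$&$R(n)$&$\beta$\\ \hline
10&$3^2\.11$&7&
28&$3^6\.5^2\.29$&20&
46&$3^{11}\.5^3\.7^2\.47$&36\\
12&$3^3\.5\.7\.13$&14&
30&$3^7\.5\.7\.11\.31$&25&
48&$3^{12}\.5^4\.7^3\.13\.17$&45\\
14&$3^4\.5$&9&
32&$3^8\.5^2\.7\.11\.17$&28&
50&$3^{13}\.5^2\.7\.11\.13\.17$&40\\
16&$3^4\.5\.17$&13&
34&$3^8\.5^2\.7$&21&
52&$3^{13}\.5^3\.7\.11\.53$&40\\
18&$3^5\.5\.7\.19$&18&
36&$3^9\.5^2\.7\.13\.19\.37$&35&
54&$3^{14}\.5^3\.7^2\.11\.19$&43\\
20&$3^6\.5^2\.7\.11$&21&
38&$3^{10}\.5^2\.7\.13$&28&
56&$3^{15}\.5^3\.7\.19\.29$&43\\
22&$3^6\.5^2\.23$&19&
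40&$3^{10}\.5^3\.7\.11\.41$&35&
58&$3^{15}\.5^3\.7\.59$&40\\
24&$3^7\.5^3\.7\.13$&25&
42&$3^{11}\.5^3\.7^2\.11\.43$&39&
60&$3^{16}\.5^4\.7^2\.11\.13\.31\.61$&59\\
26&$3^8\.5\.7$&18&
44&$3^{12}\.5^4\.7^2\.23$&39&
62&$3^{17}\.5^4\.7^2\.11\.13$&50
\end{tabular}
\vspace*{1ex}
\caption{The ratio $R(n)$ for small even $n$}\label{Ta2}
\end{center}
\end{table}

\begin{lemma}\label{L:size}
If $n\geq64$, then $R(n)\leq2^n\,\Pi(n)$.
\end{lemma}

\begin{proof}
Since $\fl{n/p^j}\geq\fl{a_j(p-1)/p}=a_j-\lceil a_j/p\rceil$, we have
\[
e_p\leq\sum_j\lceil a_j/p\rceil\leq\frac n{(p-1)^2}
+\Bigl(1-\frac1p\Bigr)\,\#\{j\geq1:\varphi(p^j)\leq n\}.
\]
If $p\geq11$ does not divide $\Pi(n)$, then $M(n)_p=((pm)!)_p$ with
$pm\leq n+2$, so $p^{e_p}$ divides $\binom{n+2}2$. If $p$ divides
$\Pi(n)$ and $p(p-1)>n$, then $e_p\leq1$. Therefore
\begin{equation}\label{E:size}
\log\frac{R(n)}{\Pi(n)}\leq\lambda n+\varepsilon+\log\binom{n+2}2.
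\end{equation}
Here $\lambda$ is the sum of $(\log p)/(p-1)^2$ over the odd primes with
$p(p-1)\leq n$, and $\varepsilon$ is the sum of $(1-1/p)\log p$ over the
odd prime powers $p^j$ with $\varphi(p^j)\leq n$ and either $j\geq2$ or
$p\leq7$. We have the following upper bounds.
\begin{center}\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|l|l|l}
range & new prime powers & $\lambda$ & $\varepsilon$\\ \hline
$64\leq n<100$ & $3,5,7,9,25,27,49,81$ & $0.4293$ & $8.85$\\
$100\leq n<156$ & $121,125$ & $0.4533$ & $12.32$\\
$156\leq n<342$ & $169,243,289,343$ & $0.4822$ & $19.75$\\
$342\leq n$ & & $0.54$ & $3.7+\frac12\sqrt n\,(1+\frac12\log n)$
\end{tabular}
\end{center}
For $\lambda$ in the last row, start from
$\sum_p(\log p)/(p^2-1)=-\zeta'(2)/\zeta(2)=0.56996\ldots$. The primes
$p\geq13$ contribute less than $0.0741$ to this sum, so
$\lambda<0.4533+\frac76\cdot0.0741<0.54$. For $\varepsilon$, the terms
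with $j=1$ total less than $3.7$. Those with $j\geq2$ contribute at most
$\log(n/(p-1))$ for each $p$, where $p-1$ is even and less than
$\sqrt n$. Their sum is thus at most $\int_0^{\sqrt n/2}\log(n/2x)\,dx$,
which gives the stated bound.

In each row, the resulting bound for \eqref{E:size}, divided by $n$, is
decreasing. At $n=64,100,156,342$ the bound is less than $44.1$, $66.3$,
$104.5$, $235.7$ respectively, and so is less than $n\log2$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:feit}}

\begin{proof}
Let $G\leq\GL_n(\Q)$ be finite of maximal order. By induction on $n$ and
Lemmas \ref{L:dmax} and~\ref{L:reflection}, we may assume that $G$ is
primitive and has no reflection. Then $n\geq2$, and $\iota=\iota(G)$ is
even by (B). We must show that $\iota\geq M(n)/\dmax(n)$. For
$n=2,\dots,9$ this ratio equals $2,1,5,3,28,2,2,2$, and for $n\geq10$ it
is at most $R(n)$. Note that $\rho_2=2^n$, and that in general the
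exponent of $q$ in $\rho_q$ is
$\sum_j\lceil\frac12\fl{n/\varphi(q^j)}\rceil$.

\smallskip\noindent\emph{Case 1: $G$ has a special element of order $3$
and rank at most $4$.}
Proposition~\ref{P:special}(i) gives $\iota\geq2^{n-1}$, which settles
$n\leq6$. For $n\geq6$, together with Proposition~\ref{P:large}, it gives
$\iota\geq35\cdot2^{n-1}\Pi(n)$. This suffices by Table~\ref{Ta2} and
Lemma~\ref{L:size}.

\smallskip
From now on there is no such element. Then $6\mid\iota$ by
Corollary~\ref{C:sylow}(iii), so we may assume that $n=6$ or $n\geq10$.
Put $b=2$ if $n=16$, and $b=4$ otherwise.

\smallskip\noindent\emph{Case 2: $G$ has a special involution of rank at
most $b$.}
Put $\sigma(n)=\rho_3\rho_5\rho_7\rho_{11}\rho_{13}/45$, a nondecreasing
function of $n$. By Proposition~\ref{P:special}(ii) and the evenness of
$\iota$, we have $\iota\geq2\sigma(n)$. The values
\[
\sigma(6)=21,\quad\sigma(10)=693,\quad\sigma(12)=45045,\quad
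\sigma(18)=25540515,\quad\sigma(20)>2^{29}
\]
and Table~\ref{Ta2} settle $n\leq31$. Keeping only the terms with
$\varphi(q^j)\leq12$, we find
\[
\sigma(n)\geq\tfrac1{45}\,3^{(n-1)/4}\,5^{(n-3)/8}\,21^{(n-5)/12}\,
11^{(n-9)/20}\,13^{(n-11)/24}>2.6^n/3700.
\]
This exceeds $2^n$ for $n\geq32$, which settles $n\leq63$. For $n\geq64$
it exceeds $143\cdot2^n$. Proposition~\ref{P:large} and
Lemma~\ref{L:size} then give
$\iota\geq\sigma(n)\Pi(n)/(11\cdot13)\geq R(n)$.

\smallskip\noindent\emph{Case 3: $G$ has no such involution.}
If $n=16$, Corollary~\ref{C:sylow} gives
$\iota\geq2^8\cdot3^3=6912>6885=R(16)$. Otherwise $\iota$ is divisible by
the nondecreasing function
\[
\tau(n)=2^{\fl{n/2}+\fl{n/4}}\,3^{\fl{n/6}+1}.
\]
The ratio $\tau(n)/2^n$ is multiplied by $9/8$ when $n$ increases by
$12$. For $0\leq n\leq11$ it is at least $9/16$, it exceeds $1$ if $n$ is
even, and it equals $3$ if $n=0$. So $\tau(n)>2^n$ if $n$ is even or
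$n\geq60$, and $\tau(n)\geq3\cdot2^n$ if $12\mid n$. Also
$\tau(20)=2654208>R(20)$. With Table~\ref{Ta2}, this settles $n\leq63$.
For $n\geq64$, Proposition~\ref{P:large} and Lemma~\ref{L:size} give
$\iota\geq\tau(n)\Pi(n)\geq R(n)$.
\end{proof}

\section{Degree and conjugate dimension over $\Q$}\label{S:numbers}

\subsection{Invariants and Hilbert irreducibility}

\begin{lemma}\label{L:hilbert}
Let $W\leq\GL(V)$ be a finite group generated by reflections, and let
$h\in\Sym V$. There is an $\al\in\Qbar$ with $d(\al)=\#(Wh)$ and
$n(\al)\leq\dim\operatorname{span}(Wh)$.
\end{lemma}

\begin{proof}
By Chevalley's theorem \cite{Ch}, $(\Sym V)^W$ is a polynomial ring over
$\Q$. The polynomial $F(T)=\prod_{h'\in Wh}(T-h')$ has coefficients in
this ring. It is irreducible over the fraction field, since $W$ permutes
its roots transitively. By Hilbert's irreducibility theorem
\cite[Chapter 3]{Se2}, some homomorphism $\phi\colon(\Sym V)^W\to\Q$
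takes $F$ to an irreducible polynomial. As $\Sym V$ is integral over its
invariants, $\phi$ extends to a homomorphism $\Sym V\to\Qbar$. Take
$\al=\phi(h)$; its conjugates are the $\phi(h')$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}

\begin{proof}
The $d(\al)$ conjugates span a space of dimension $n$, so
$n\leq d(\al)$. The Galois group of the field they generate acts
faithfully on that space and transitively on the conjugates. Hence
$d(\al)\leq\dmax(n)$ by Theorem~\ref{T:feit}. (If $n=0$, then $\al=0$ and
$d(\al)=1$.)

To attain the lower bound, choose a prime $\ell\equiv1\pmod n$, and let
$\al=\sum\zeta_\ell^a$, where $a$ runs over the subgroup of index $n$ in
$(\Z/\ell\Z)^*$. The conjugates of $\al$ are the sums over the $n$
cosets. They are linearly independent, because
$\zeta_\ell,\dots,\zeta_\ell^{\ell-1}$ are.

To attain the upper bound, let $G$ be the group in Table~\ref{Ta1}, and
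choose $v\in\Q^n$ with trivial stabilizer in $G$. If $n\neq6$, then $G$
is a reflection group, and we apply Lemma~\ref{L:hilbert} with $W=G$ and
$h=v$. If $n=6$, we apply it to the reflection group
$W(E_6)\times W(A_1)$ on $\Q^6\oplus\Q z$, with $h=vz$, whose orbit is
$(Gv)z$. In both cases we obtain $\al$ with $d(\al)=\dmax(n)$ and
$n(\al)\leq n$. Since $\dmax$ is strictly increasing by
Lemma~\ref{L:dmax}, the upper bound already proved forces $n(\al)=n$.
\end{proof}

\end{document}
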